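# Optimal transport on compact Ma–Trudinger–Wang manifolds is smooth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed Riemannian manifold satisfying the weak Ma–Trudinger–Wang condition. We prove that the optimal map between positive Lipschitz densities stays a definite distance from the cut locus, and that between smooth positive densities it is a smooth diffeomorphism. Conjugate cut points of any multiplicity are allowed. With Loeper's converse, this characterizes the closed manifolds on which optimal transport is smooth.

## 1. Introduction

Let $M$ be a smooth closed connected Riemannian manifold of dimension $n\ge2$, and let $c=d^2/2$. Let $I(x)\subset T_xM$ be the open set of velocities whose geodesics minimize beyond time $1$. By McCann's theorem [Mc], the optimal map between probability densities $f,g$ has the form $T(x)=\exp_x\nabla u(x)$.

For $p\in I(x)$ put $A(p)=-\nabla^2c(\cdot,\exp_xp)|_x$. We write $A[\xi]=\langle A\xi,\xi\rangle$, and $\partial_w$ for the derivative in $p$ in the direction $w$. The weak Ma–Trudinger–Wang condition is
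$$\partial_w^2A(p)[\xi]\ge0\qquad\text{for all }x\in M,\ p\in I(x),\ \xi\perp w.\tag{MTW}$$

**Theorem 1.** *Assume (MTW), and let $f,g$ be positive probability densities.*

1. *If $B=\|\nabla\log f\|_\infty+\|\nabla\log g\|_\infty$ is finite, then*
$$\big(1+e^{-C(1+B)^2}\big)\nabla u(x)\in I(x)\quad\text{for a.e. }x,$$
*where $C$ depends only on $M$.*
2. *If $f,g\in C^{k,\alpha}$ with $k\ge2$ and $0<\alpha<1$, then $T$ is a $C^{k+1,\alpha}$ diffeomorphism. The norms of $T$ and $T^{-1}$ are bounded in terms of $M,k,\alpha$ and the $C^{k,\alpha}$ norms of $\log f,\log g$.*

If (MTW) fails, some pair of smooth positive densities has a discontinuous optimal map ([L1]; see [V, Chapter 12]). This gives the following characterization.

**Corollary 2.** *The optimal map between every pair of smooth positive densities on $M$ is a smooth diffeomorphism if and only if $M$ satisfies (MTW).*

In particular, smoothness holds on all closed non-negatively cross-curved manifolds. These include the Riemannian submersion quotients of products of round spheres, for which Kim and McCann conjectured regularity [KM].

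### Previous results

For smooth costs, the regularity theory is due to Ma–Trudinger–Wang [MTW], Trudinger–Wang [TW], Loeper [L1], Figalli–Kim–McCann [FKM1] and Liu–Trudinger–Wang [LTW]. On a closed manifold the cost is singular at the cut locus. The obstacle to smoothness is therefore the *stay-away property* in part 1 of the theorem; see the survey [DF]. Smoothness was known in special cases, including:

- flat tori [CE], round spheres [DL, L2] and complex projective spaces [KM];
- nonfocal manifolds satisfying the strict MTW condition [LV];
- nearly spherical manifolds [DG, GY];
- products of round spheres [FKM2];
- densities that are sufficiently close to each other [W].

The strongest general results are in two recent preprints of OpenAI. The first proves Villani's conjecture that (MTW) implies convexity of every $I(x)$ [O1]. The second proves that $T$ and $T^{-1}$ are Hölder continuous when the densities are bounded above and below [O2]. It allows $T(x)$ to be conjugate to $x$, and it gives no higher regularity. The stay-away estimate and smoothness under (MTW) alone are the new results here. We do not use the Hölder theorem.

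### Results we quote

Besides standard Riemannian geometry and elliptic theory, we use three facts.

- **(C)** Under (MTW), every $I(x)$ is convex [O1, Theorem 1.1].
- **(L)** Under (MTW) and (C), for all $x,x'$ the function $p\mapsto\frac12|p|^2-c(x',\exp_xp)$ has convex sublevel sets in $\overline{I(x)}$. This is the global form of Loeper's maximum principle [FRV, Lemma 3.1]; see also [O1, Theorem 1.2].
- **(D)** Points joined to $x$ by at least two minimizing geodesics are dense in the cut locus of $x$ [Bi].

Only (C) rests on a preprint.

### Method

We apply the maximum principle to a logarithmic distance, measured in $TM$, from the graph of $\nabla u$ to the tangent cut locus.

The linearized equation splits into two halves, one for each endpoint of the transport geodesic (§4). The set of minimizing geodesics is convex when either endpoint is fixed, but in the linearized equation both endpoints move slightly. In §3 we show that convexity survives this motion in all directions but one.

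The error in the remaining direction, and the error from the densities, are absorbed by a nonlocal barrier (§5). It uses *two* targets, because the estimate for a single target degenerates on a hypersurface.

The use of (MTW) along the chord between two minimizing velocities comes from [LV]. The midpoint Hessian and the convexity statement (2.4) below also appear in [O2]. The logarithmic distance is modelled on Oka's lemma in complex analysis.

## 2. Preliminaries

Until §7, large constants $C$ and small constants $\kappa>0$ depend only on $M$, and $\sim$ denotes comparability up to such constants. All estimates concern geodesics of bounded speed.

### The space of geodesics

Identify $\gamma=(x,p)\in TM$ with $\gamma(t)=\exp_x(tp)$. Its *reversal* is $(y,q)=(\gamma(1),-\dot\gamma(1))$. A tangent vector $e\in T_\gamma TM$ is a Jacobi field $J$, and we write
$$(\xi,\eta)=(J(0),J'(0)),\qquad(\bar\xi,\bar\eta)=(J(1),-J'(1)).$$
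Every construction below has a reversed version, marked with a bar.

Embed $M$ isometrically in $\mathbb R^d$, and embed $TM$ in $\mathbb R^{4d}$ by $\gamma\mapsto(x,p,y,q)$. Differences, norms and accelerations in $TM$ refer to this embedding. Thus $|e|\sim|J(t)|+|J'(t)|$ for $t\in[0,1]$.

Put $\mathcal I=\bigcup_xI(x)$ and $\mathcal C=TM\setminus\mathcal I$. The set $\mathcal I$ is open and invariant under reversal. Its closure is the compact set of geodesics that minimize on $[0,1]$. Define
$$(\mathcal E_{a,b}\gamma)(t)=\gamma(-a+(1+a+b)t),$$
and let $X_0=\partial_b\mathcal E_{a,b}$ and $X_1=\partial_a\mathcal E_{a,b}$ at $a=b=0$. Then $X_0$ has $(\xi,\eta)=(0,p)$, and $X_1$ is its reversed version.

### Hessians

For $\frac12\le t\le1$ and $tp\in I(x)$, put $A_t(p)=A(tp)/t$ and $Y_t=\partial_p\exp_x(tp)$. The Jacobi equation and semiconcavity of $c$ give
$$J(t)=Y_t(\eta-A_t\xi),\qquad A_t(p)p=-p/t,\qquad A_t\ge-C,\tag{2.1}$$
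$$\partial_tA_t[\xi]=|J'(t)|^2\quad\text{if }J(t)=0.\tag{2.2}$$

Let $\hat A_t=A_t+t^{-1}\mathrm{Id}$. By (2.2), $\partial_t\hat A_t[\xi]\ge\kappa|\hat A_t\xi|^2-C|\xi|^2$. Differentiate $\hat A$ along the straight path from $(t',\xi')$ to $(t,\xi)$ and complete the square. For $t'<t$ this gives
$$\hat A_{t'}(p)[\xi']\le\hat A_t(p)[\xi]+C\frac{|\xi-\xi'|^2}{t-t'}+C(t-t')|\xi|^2.\tag{2.3}$$

Suppose $\langle p,w\rangle\ne0$, and put $\sigma=\langle\xi,w\rangle/\langle p,w\rangle$. Then
$$\tau\longmapsto\hat A_t(p+\tau w)[\xi+\tau\sigma w]\quad\text{is convex while }t(p+\tau w)\in I(x).\tag{2.4}$$
Indeed, $\hat A_t(p+\tau w)$ annihilates $p+\tau w$. So the argument can be replaced by $\xi-\sigma p$, which is orthogonal to $w$, and (MTW) applies.

The form $A_t$ blows up at conjugate points, so we also need a smooth substitute. Let $\gamma\in\overline{\mathcal I}$, $\frac34\le t\le1$ and $Y=Y_{1/2}$. Define $Q_t(p)[\zeta]$ to be the Hessian at $\gamma(\frac12)$, in the direction $Y\zeta$, of
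$$m\longmapsto2c(x,m)+\frac{c(m,\gamma(t))}{t-1/2}.$$
It extends smoothly to a neighbourhood of $\overline{\mathcal I}\times[\frac34,1]$, and $Q_1\ge0$ on $\overline{\mathcal I}$. If $J(\frac12)=Y\zeta$ and $J(t)=0$, then $|e|\sim|\zeta|$ and
$$\xi=Q_t\zeta,\qquad\partial_tQ_t[\zeta]=-|J'(t)|^2\le-\kappa|\zeta|^2.\tag{2.5}$$
The first identity is the linearized critical point equation in $m$. The second is (2.2) on $[\frac12,t]$. By (2.1), $Q_t=(A_t-A_{1/2})^{-1}$ when $tp\in I(x)$. In particular $Q_tp=p/(2-1/t)$.

### Lines

A *$t$-line* is a curve $\gamma_\tau$ in $TM$ such that $\tau\mapsto\gamma_\tau(t)$ is a geodesic and $\nabla_\tau^2\dot\gamma_\tau(t)=0$. Each $e$ is the initial velocity of one $t$-line. Let $D_t^2F[e]$ be the second derivative of a function $F$ along it, and let $\Gamma_t[e]$ be the covariant acceleration of $x_\tau=\gamma_\tau(0)$.

The expression $\Gamma_t[e]$ is quadratic in $e$ and smooth in $(t,\gamma)$, and $\Gamma_0=0$. Moreover,
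$$\langle\Gamma_t[e],w\rangle=-\partial_wA_t(p)[\xi]\qquad\text{if }J(t)=0\text{ and }tp\in I(x).\tag{2.6}$$
To see this, note that $z=\gamma_\tau(t)$ is fixed and $\nabla_zc(x_\tau,z)$ is affine in $\tau$. Differentiate twice and pair with $Y_tw$.

### Corners

Suppose a path from $x$ to $y$ consists of minimizing geodesics on $[0,1-s]$ and $[1-s,1]$, where $0<s\le\frac12$. If its action $\frac12\int|\text{velocity}|^2$ is at most $c(x,y)+h$, then
$$|\text{jump of the velocity}|\le C\sqrt{h/s}.\tag{2.7}$$
Indeed, $z\mapsto c(x,z)/(1-s)+c(z,y)/s-c(x,y)$ is nonnegative and semiconcave with constant $C/s$. At the corner its value is at most $h$, and the jump is, up to sign, a supergradient.

## 3. The boundary of $\mathcal I$

For $\gamma=(x,p)$ and $w\in T_xM$, define the excess action
$$\Phi(\gamma,w)=\tfrac14|p+w|^2+2c\big(\exp_x\tfrac{p+w}2,\ \exp_xp\big)-\tfrac12|p|^2 .$$
It is nonnegative for $\gamma\in\overline{\mathcal I}$. For $\gamma$ near $\overline{\mathcal I}$ it is smooth near $w=0$ and vanishes there to second order. Hence
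$$\Psi(\gamma,r,\omega)=r^{-2}\Phi(\gamma,r\omega)$$
extends smoothly to $r=0$, with $\Psi(\gamma,0,\omega)=\frac12Q_1[\omega]$.

Consider the compact set of triples with $|\omega|=1$ for which $p$ and $p+r\omega$ are minimizing velocities with the same endpoint. The function $\Psi$ is smooth near this set, so its derivatives are uniformly bounded on a neighbourhood of it.

**Lemma 3.** *For each $\gamma=(x,p)\in\partial\mathcal I$ there are a covector $\nu$ on $T_\gamma TM$, a number $r\ge0$ and a unit vector $k\in T_xM$ with the following properties.*

*(a) $|\nu|\le C$ and $\nu(X_0),\nu(X_1)\ge\kappa$. A curve leaving $\gamma$ with velocity $e$, where $\nu(e)>0$, lies initially in $\mathcal C$.*

*(b) $p+rk\in\overline{I(x)}$, $\ \langle p,k\rangle=-r/2$, $\ \Psi(\gamma,r,k)=0$, and $Q_1[k]\le Cr^2$.*

*(c) If $\nu(e)=0$ and $\xi=0$, the $0$-line with velocity $e$ lies in $\mathcal C$.*

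*(d) Let $L\ge1$ and $\mu>0$, and suppose*
$$|e|\le1,\qquad\nu(e)=0,\qquad|\xi|\le\mu,\qquad|\langle\eta,k\rangle|\le L(r+\mu).$$
*Then some smooth curve in $\mathcal C$ passes through $\gamma$ with velocity $e$, and with acceleration within $C_L\mu$ of that of the $0$-line.*

*The reversed versions of (b)–(d) hold with the same $\nu$ and suitable $\bar r,\bar k$.*

**Proof.** *Step 1: two minimizing geodesics.* Suppose that $\gamma'=(x,p')\ne\gamma$, with reversal $(y,q')$, also minimizes from $x$ to $y$. Put
$$w=p'-p=rk,\qquad\bar w=q'-q=\bar r\bar k.$$
Then $r\sim\bar r$, and the first three assertions of (b) hold.

Since $\Psi(\gamma,\cdot,\cdot)\ge0$, we have $\partial_\omega\Psi=0$ at $(\gamma,r,k)$. So $\nu=-d_\gamma\Psi$ does not depend on how $k$ is extended, and $|\nu|\le C$. The first variation formula gives
$$r^2\nu(e)=\langle w,\xi\rangle+\langle\bar w,\bar\xi\rangle.\tag{3.1}$$
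Thus $\nu(X_1)=\frac12$ and $\nu(X_0)=\bar r^2/(2r^2)$. The reversed construction gives the covector $(r/\bar r)^2\nu$.

Let $H(e,\dot\omega)$ be the second derivative of $\Psi(\gamma_\tau,r,\omega_\tau)$, where $\gamma_\tau$ is the $1$-line with velocity $e$, $\omega_0=k$ and $\nabla_\tau\omega|_0=\dot\omega$. It is a quadratic form with bounded coefficients. We claim that if
$$|e|\le2,\qquad|\nu(e)|+|\bar\xi|\le2\mu,\qquad|\langle\bar\eta,\bar k\rangle|\le2L(\bar r+\mu),$$
then there is $\dot\omega$ with
$$|\dot\omega|\le C/\mu,\qquad H(e,\dot\omega)\le C_L\mu.\tag{3.2}$$

*Step 2: proof of (3.2).* If $\mu>\frac14$, take $\dot\omega=0$. Assume $\mu\le\frac14$. Write $Q_t'=Q_t(p')$ and $\mathcal RF=F(p')-F(p)-\partial_wF(p)$, and define
$$\mathcal B_t(\zeta,\vartheta)=-(\mathcal RA_{1/2})[Q_t\zeta]+(\mathcal RQ_t)[\zeta]+2\langle(Q_t'-Q_t)\zeta,\vartheta\rangle+Q_t'[\vartheta].$$

Let $e_\zeta$ be the Jacobi field with $J(\frac12)=Y\zeta$ and $J(1)=0$, so that $\xi=Q_1\zeta$. Move $\gamma$ along the corresponding $1$-line, and move the midpoint $m$ of $\gamma'$ with velocity $Y(p')(\zeta+\vartheta)$. The second derivative of $2c(x,m)+2c(m,y)$ is
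$$-A_{1/2}(p')[\xi]-2\langle\xi,\zeta+\vartheta\rangle+Q_1'[\zeta+\vartheta]-\langle p',\Gamma_1[e_\zeta]\rangle.$$
The second derivative of $\frac12|p|^2$ is the same expression with $p'=p$ and $\vartheta=0$. By (2.6) and continuity up to $\partial\mathcal I$,
$$\langle w,\Gamma_1[e_\zeta]\rangle=\partial_wQ_1[\zeta]-\partial_wA_{1/2}[\xi].$$
Subtracting, and using (2.1) to compute $\dot\omega$, we get
$$r^2H(e_\zeta,\dot\omega)=\mathcal B_1(\zeta,\vartheta),\qquad r\dot\omega=\vartheta+\big(A_{1/2}(p')-A_{1/2}(p)\big)\xi.\tag{3.3}$$

Set $t=1-\mu$, and choose $\zeta_0$ with $|e_{\zeta_0}-e|\le C\mu$. By (3.1), $|\langle Q_1\zeta_0,w\rangle|\le C\mu r^2$.

The field $e_\zeta$ has $\bar\eta=\bar Y^{-1}Y\zeta$. Comparing the midpoints of $\gamma$ and $\gamma'$ gives $\bar Y^{-1}Yw=\bar w+O(r^2)$. So (2.5), polarized, and the hypothesis on $\bar\eta$ give $|\langle\partial_tQ_t\zeta_0,w\rangle|\le C_Lr(r+\mu)$ at time $1$. By Taylor's formula,
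$$|\langle\zeta_0,Q_tw\rangle|\le C_L\,\mu\,r(r+\mu).$$

On the other hand, $Q_t\ge\kappa\mu$, and $|\langle Q_tw,p\rangle|=|\langle w,Q_tp\rangle|\ge r^2/2$. Hence $|Q_tw|\ge\kappa r(r+\mu)$. The orthogonal projection $\zeta$ of $\zeta_0$ onto $(Q_tw)^\perp$ therefore satisfies
$$|\zeta|\le C,\qquad|e_\zeta-e|\le C_L\mu,\qquad Q_t\zeta\perp w.$$

Take $\vartheta=-(Q_t')^{-1}(Q_t'-Q_t)\zeta$, so that $|\vartheta|\le Cr/\mu$. Since $Q_t^{-1}=A_t-A_{1/2}$, substitution gives
$$\mathcal B_t(\zeta,\vartheta)=-(\mathcal RA_t)[Q_t\zeta]\le0.$$
The inequality is (MTW) on the segment $t[p,p']$, which lies in $I(x)$ by (C).

Now integrate the time derivative of $\mathcal B$ from $t$ to $1$, with $\zeta,\vartheta$ fixed. By (2.5),
$$\mathcal B_1(\zeta,\vartheta)\le\mu\big(Cr^2+Cr|\vartheta|-\kappa|\vartheta|^2\big).$$
With $\dot\omega$ as in (3.3) we have $|\dot\omega|\le C+|\vartheta|/r$. Therefore
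$$H(e,\dot\omega)\le H(e_\zeta,\dot\omega)+C_L\mu(1+|\dot\omega|)\le\mu\Big(C_L+C_L\frac{|\vartheta|}r-\kappa\frac{|\vartheta|^2}{r^2}\Big)\le C_L\mu.$$

*Step 3: all boundary points.* By (D), every $\gamma\in\partial\mathcal I$ is a limit of points treated in Step 1. Indeed, if $\gamma$ is the only minimizing geodesic from $x$ to $y$, then minimizing geodesics from $x$ to points tending to $y$ converge to $\gamma$.

Pass to a subsequence along which $r,k,\bar r,\bar k$ and $r/\bar r$ converge. Since $\Psi$ is smooth also at $r=0$, the bounds on $\nu=-d_\gamma\Psi$ and the first three assertions of (b) pass to the limit. So does (3.2), for each fixed $\mu$ and each $e$ satisfying the reversed hypotheses of (d).

Geodesics at which $\Psi<0$ lie in $\mathcal C$. This gives (a). It also gives the reversed version of (d): take $\mathcal E_{C'\mu\tau^2,0}\gamma_\tau$, where $\gamma_\tau$ is the $1$-line and $C'$ is a large multiple of $C_L$. Statement (d) follows by symmetry.

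The nonnegative function $\Psi(\gamma,\cdot,k)$ vanishes at $r$. Hence $Q_1[k]\le Cr^2$ for small $r$, and this bound is trivial otherwise.

Finally, (a) and (C) show that $\nu(0,p''-p)\le0$ for $p''\in I(x)$. The inequality is strict because $I(x)$ is open and $\nu(X_0)\neq0$. This proves (c). ∎

## 4. The linearized equation

Let $f,g$ be smooth and positive. Call a smooth function $u$ a *classical solution* if
$$\Lambda=\{(x,\nabla u(x))\}\subset\mathcal I$$
and $T=\exp\nabla u$ is a diffeomorphism carrying $f$ to $g$.

Any minimum point $x$ of $u+c(\cdot,y)$ satisfies $T(x)=y$, by semiconcavity of $c$. So the function $v$ defined by $v(Tx)=-u(x)-c(x,Tx)$ satisfies $u(x)+v(y)+c(x,y)\ge0$. Thus $T$ is optimal, and the reversal of $\Lambda$ is the graph of $\nabla v$.

The form $W=\nabla^2u-A_1$ is nonnegative and $dT=Y_1W$, so $W>0$. Put
$$R=\nabla^2u-A_{1/2},\qquad U=R^{-1},\qquad\text{so that}\quad0<U<Q_1\le C.$$
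For $e\in T_\gamma\Lambda$ we have $|e|\sim|R\xi|$.

A *$0$-frame* is a basis $e_1,\dots,e_n$ of $T_\gamma\Lambda$ with $\sum\xi_i\otimes\xi_i=U$. A *$1$-frame* $\bar e_1,\dots,\bar e_n$ is the reversed notion. Define
$$\mathcal LF=\sum_iD_0^2F[e_i]+\sum_iD_1^2F[\bar e_i],$$
$$\|dF\|^2=\sum_i\big(dF(e_i)^2+dF(\bar e_i)^2\big),\qquad\mathcal T=\sum_i\big(|e_i|^2+|\bar e_i|^2\big).$$
These do not depend on the frames, and $\mathcal T\sim\operatorname{tr}R+\operatorname{tr}\bar R$. The energy $E=\frac12|p|^2$ has $D_0^2E[e]=|\eta|^2$ and $D_1^2E[e]=|\bar\eta|^2$. Hence
$$\mathcal LE\ge\kappa\mathcal T-C.\tag{4.1}$$

**Lemma 4.** *Let $F$ be smooth near $\gamma\in\Lambda$ in $TM$, with $dF=0$ on $T_\gamma\Lambda$. Let $F''$ be the Hessian of $F|_\Lambda$ at this critical point. Then*
$$\Big|\sum_iF''[e_i]+\sum_iF''[\bar e_i]-\mathcal LF\Big|\le C(1+B)|dF|.$$

**Proof.** Let $F_x,F_p$ be the horizontal and vertical gradients. Since $F_x+\nabla^2u\,F_p=0$, the Hamiltonian vector $X=(F_p,-F_x)$ is tangent to $\Lambda$.

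The curve $\tau\mapsto(\exp_x\tau\xi,\nabla u)$ differs from the $0$-line by the vertical acceleration $\nabla^2_{\xi,\xi}\nabla u$. Commuting derivatives and using $U\le C$, we obtain
$$\sum_i\big(F''[e_i]-D_0^2F[e_i]\big)=\operatorname{tr}\big(U\,\nabla_{F_p}\nabla^2u\big)+O(|dF|)=X\log\det R+O(|dF|).$$
Reversal changes the sign of the symplectic form, so the $1$-frame contributes $-X\log\det\bar R+O(|dF|)$.

The maps from $x$ and from $y$ to the midpoint have differentials $YR$ and $\bar Y\bar R$. The Jacobian equation therefore reads
$$\frac{\det R}{\det\bar R}=\frac{f(x)\,|\det\bar Y|}{g(y)\,|\det Y|}.$$
The logarithm of the right side is a function on $\overline{\mathcal I}$ with gradient at most $C(1+B)$. Since $|X|\le C|dF|$, the lemma follows. ∎

## 5. A barrier with two targets

Fix a classical solution. For $0<s\le\frac1{20}$ and $t=1-s$, put
$$u_t(z)=\min_{x'}\big[u(x')+c(x',z)/t\big],\qquad G_s(x,z)=u(x)+c(x,z)/t-u_t(z)\ge0.$$

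The map $x\mapsto\exp_x(t\nabla u)$ is homotopic to the identity, hence onto. So each $z$ equals $\gamma_z(t)$ for some $\gamma_z\in\Lambda$. Combining this with $u+v+c\ge0$ and $c(x,y)\le c(x,z)/t+c(z,y)/s$ gives
$$-u_t(z)=\min_y\big[v(y)+c(z,y)/s\big].\tag{5.1}$$
This minimum, and the one defining $u_t$, are attained at the endpoints of $\gamma_z$.

Let $\gamma'$ minimize from $x$ to $z$ on $[0,t]$. Applying (2.7) to $\gamma'$ followed by $\gamma_z|_{[t,1]}$ gives
$$|\gamma'-\gamma_z|\le C\sqrt{G_s(x,z)/s}.\tag{5.2}$$

Let $r>0$ and let $k\in\mathbb R^d$ be a unit vector. Call $p,p_1,p_2\in T_xM$ an *$(r,k,\theta)$-fork* if
$$|p_1-p-rk|\le\theta r,\qquad|p_2-p-\tfrac r2k|\le\theta r,\qquad\big||p_1|^2-|p_2|^2-\tfrac14r^2\big|\le\theta r^2.$$
The model consists of two vectors $p,p_1$ of equal length and their midpoint $p_2$.

**Lemma 5.** *Let $(x,p)\in\Lambda$, and let $p,p_1,p_2$ be an $(r,k,\frac1{100})$-fork with $tp_j\in\overline{I(x)}$. Put $w_j=p_j-p$ and $z_j=\exp_x(tp_j)$. Then $G_s(\cdot,z_j)$ has a smooth upper support $G^j$ at $x$, with gradient $-w_j$, such that*
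$$\sum_jm_j\mathcal LG^j\le C(1+s\mathcal T)+\frac C{sr^2}\sum_j\|dG^j\|^2$$
*whenever $m_1,m_2\in[\frac13,\frac23]$ and $m_1+m_2=1$.*

**Proof.** Put $t_1=1-2s$, and let $G^j=u+c(\cdot,\exp_xt_1p_j)/t_1+\text{const}$, with the constant chosen to give equality at $x$. This is an upper support, with Hessian $\nabla^2u-A_{t_1}(p_j)\le R+C$. Hence the $0$-frame contributes at most $C$.

Take the $1$-frame to be an eigenframe of $\bar R$. Each of its vectors $e$ then has $|\bar\xi||e|\le C$. Put
$$\mu=s+\frac{|\bar\xi|}{|e|},\qquad\mathrm{Er}=\mu|e|^2+\frac1{\mu r^2}\sum_j\langle\xi,w_j\rangle^2.$$
It suffices to prove $\sum m_jD_1^2G^j[e]\le C\,\mathrm{Er}$. If $\mu>\frac18$, this follows from $D_1^2G^j[e]\le C|e|^2$.

Otherwise put $t_2=1-3\mu$ and $t_3=1-4\mu$. Choose a Jacobi field $e'$ vanishing at $t_3$ with $|e'-e|\le C\mu|e|$. Let $\xi'$ be its initial value, and put
$$\ell(w)=\hat A_{t_3}(p)[\xi']+\partial_w\hat A_{t_3}(p)[\xi'].$$
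By (2.1) and (2.6), $|\hat A_{t_3}(p)\xi'|\le C|e|$ and
$$D_1^2G^j[e]=\langle\xi,\eta\rangle-\langle w_j,\Gamma_1[e]\rangle-A_{t_1}(p_j)[\xi]=\ell(w_j)-\hat A_{t_1}(p_j)[\xi]+O(\mu|e|^2).\tag{5.3}$$

Call $w\in[w_1,w_2]$ *good* if $|\langle p,w\rangle|\ge r^2/30$. For good $w$, the number $\sigma=\langle\xi',w\rangle/\langle p,w\rangle$ satisfies $|\sigma w|^2\le C\mu\,\mathrm{Er}$. The tangent line inequality for (2.4), followed by (2.3), gives
$$\ell(w)\le\hat A_{t_3}(p+w)[\xi'+\sigma w]+C|e||\sigma w|\le\hat A_{t_2}(p+w)[\xi]+C\,\mathrm{Er}.\tag{5.4}$$
If both $w_j$ are good, then (5.3), (5.4) and (2.3) finish the proof.

Suppose one of them is not good. Put $w_*=\sum m_jw_j$ and $p_*=p+w_*$. The fork inequalities give
$$\langle p,w_1-w_2\rangle=\tfrac12\big(|p_1|^2-|p_2|^2\big)-\tfrac12\big(|w_1|^2-|w_2|^2\big)\in[-0.271r^2,-0.229r^2]$$
and $\langle w_*,w_1-w_2\rangle\ge0.31r^2$. Consequently $w_*$ is good, and $\langle p_*,p_1-p_2\rangle\ge r^2/30$.

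Apply (2.4) with base point $p_*$ and direction $p_1-p_2$, and then apply (2.3). This gives
$$\hat A_{t_2}(p_*)[\xi]\le\sum_jm_j\hat A_{t_1}(p_j)[\xi]+C\,\mathrm{Er}.$$
Since $\sum m_j\ell(w_j)=\ell(w_*)$, (5.3) and (5.4) again finish the proof. ∎

We now assemble the barrier. Fix constants $C_1,S,\rho_*>0$, a unit vector $k\in\mathbb R^d$, and $\varrho\le2\operatorname{diam}M$. An *anchor of type $(k,\varrho)$* is a tuple $\mathfrak a=(\gamma_0,p_1,p_2,r,\rho_0)$ such that:

- $\gamma_0=(x_0,p_0)\in\Lambda$, $\ 0<\rho_0\le\rho_*$, and $\sqrt{\rho_0}\le r\le\varrho$;
- $p_0,p_1,p_2$ is an $(r,k,\frac1{400})$-fork;
- with $s=S\rho_0$, $t=1-s$, $h=C_1\rho_0r^2$ and $z_j=\exp_{x_0}(tp_j)$, we have $tp_j\in\overline{I(x_0)}$ and $G_s(x_0,z_j)\le h$.

Let $\phi(\tau)=\tau+\log(1+\tau)$. For $\gamma=(x,p)$ and $\lambda\in\mathbb R$, define
$$\beta_{\mathfrak a}(\gamma,\lambda)=\sum_{j=1}^2\phi\Big(\frac{G_s(x,z_j)}h\Big)+10^6\,\frac{|\gamma-\gamma_0|^2}{r^2}+(\lambda-\log\rho_0)^2-4.$$

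**Lemma 6.** *Given $C_1$, choose $S$ large and then $\rho_*$ small. Let $\gamma=(x,p)\in\Lambda$ and $\rho=e^\lambda\le\rho_*$.*

*(a) Suppose $\sqrt\rho\le r\le\varrho$, and let $k_0\in T_xM$ be a unit vector with*
$$|k_0-k|\le10^{-3},\qquad\tfrac12(p+rk_0)\in I(x),\qquad\Psi(\gamma,r,k_0)\le C_1\rho.$$
*Then $\beta_{\mathfrak a}(\gamma,\lambda)<0$ for some anchor of type $(k,\varrho)$.*

*(b) Let $\mathfrak a$ be any anchor of type $(k,\varrho)$ with $\beta_{\mathfrak a}(\gamma,\lambda)\le0$, and let $r$ be its size parameter. Then $\beta_{\mathfrak a}$ has a smooth upper support $\tilde\beta$ at $(\gamma,\lambda)$, with the same dependence on $\lambda$, such that*
$$r^2|d_\gamma\tilde\beta|\le\frac C\rho,\qquad r^2\mathcal L\tilde\beta\le C\Big(\mathcal T+\frac1\rho\Big)-\kappa\frac{U[\hat w]}{\rho^2}$$
*for some unit vector $\hat w\in T_xM$ with $|\hat w-k|\le\frac1{50}$. Here $C,\kappa$ may depend on $C_1,S$.*

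**Proof.** (a) Take $\gamma_0=\gamma$ and $\rho_0=\rho$. The broken geodesic defining $\Phi(\gamma,rk_0)$ has action at most $c(x,y)+h$. Let $z_1$ be its position at time $t$, and let $tp_1$ be a minimizing velocity from $x$ to $z_1$. Then
$$0\le c(x,z_1)/t+c(z_1,y)/s-c(x,y)\le h.\tag{5.5}$$
By (5.1), $G_s(x,z_1)\le h$. Applying (2.7) at times $\frac12$ and $t$ gives
$$|p_1-p-rk_0|\le C\sqrt{h/s}=Cr\sqrt{C_1/S}.$$
The speed on $[t,1]$ is $|p|+O(r)$, so (5.5) also gives
$$\big||p_1|^2-|p|^2\big|\le C(h+sr)\le C(C_1\rho+S\sqrt\rho)\,r^2.$$

Put $p_2=\frac12(p+p_1)$. For $S$ large and $\rho_*$ small, the parallelogram identity shows that $p,p_1,p_2$ is an $(r,k,\frac1{400})$-fork.

By (L), the function $p'\mapsto G_s(x,\exp_xtp')$ has convex sublevel sets in $t^{-1}\overline{I(x)}$. It vanishes at $p$, so $G_s(x,z_2)\le h$. Thus we have an anchor, and $\beta_{\mathfrak a}\le2\phi(1)-4<0$.

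(b) We have $G_s(x,z_j)\le4h$, $\ |\gamma-\gamma_0|\le r/500$ and $\rho\sim\rho_0$. Let $tp_j'$ be minimizing velocities from $x$ to $z_j$. By (5.2), used at both $x$ and $x_0$,
$$|p_j'-p_j|\le Cr\sqrt{C_1/S}.$$
The identity
$$\tfrac t2\big(|p_1'|^2-|p_2'|^2\big)=G_s(x,z_1)-G_s(x,z_2)+u_t(z_1)-u_t(z_2)$$
and its analogue at $x_0$ show that $|p_1'|^2-|p_2'|^2=|p_1|^2-|p_2|^2+O(h)$. So $p,p_1',p_2'$ is an $(r,k,\frac1{100})$-fork.

Define $\tilde\beta$ using the supports $G^j$ of Lemma 5. On $[0,4]$ we have $1\le\phi'\le2$ and $\phi''\le-\frac1{25}$. Apply Lemma 5 with weights proportional to $\phi'(G^j/h)$:
$$\mathcal L\tilde\beta\le\frac Ch(1+s\mathcal T)+\frac1{h^2}\Big(\frac{CC_1}S-\frac1{25}\Big)\sum_j\|dG^j\|^2+\frac{C\mathcal T}{r^2}.$$
In this display $C$ is independent of $C_1,S$. So the bracket is at most $-\frac1{50}$ for large $S$.

Finally, $\|dG^1\|^2\ge U[w_1]$, where $w_1=p_1'-p$. Take $\hat w=w_1/|w_1|$. The gradient bound follows from $|dG^j|\le Cr$. ∎

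## 6. The stay-away estimate

**Proposition 7.** *Every classical solution satisfies $\operatorname{dist}(\Lambda,\mathcal C)\ge e^{-C(1+B)^2}$.*

**Proof.** We choose constants in the order $L_0$, $C_1$, $S$, $(N,\varepsilon)$, $r_0$, $\rho_*$, all depending only on $M$. Last we choose $K=K_0(1+B)^2$, with $K_0$ large and depending only on $M$. Unprimed constants below are independent of $N,\varepsilon,r_0,K$. Primed constants may depend on $N,\varepsilon,r_0$, but not on $K$ or $B$.

### Step 1: the test function

We need a logarithmic measure of the size of $(a,b)$ that is concave in each variable separately. On the cone where $\max(a,b)>0$ and $\min(a,b)\ge-L_0\max(a,b)$, put
$$\lambda(a,b)=\log\max(a,b)+\chi\Big(\frac{\min(a,b)}{\max(a,b)}\Big),\qquad\chi(\tau)=\tfrac35(3\tau-\tau^2),\qquad\rho=e^\lambda.$$
Then $\rho\sim|a|+|b|$. For the branch $\log b+\chi(\tau)$, with $\tau=a/b\le1$, we have
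$$b\lambda_a=\chi'>0,\qquad b\lambda_b=1-\tau\chi'>0,$$
$$b^2\lambda_{aa}=-\tfrac65,\qquad b^2\lambda_{bb}=-1+\tfrac{18}5\tau(1-\tau)\le-\tfrac1{10}.\tag{6.1}$$
Since $\chi'(1)>\frac12$, the function $\lambda$ is the minimum of its two smooth branches near the diagonal $a=b$.

Fix a finite $10^{-3}$-net of the unit sphere in $\mathbb R^d$. For $k$ in this net and $\varrho\in\{r_0,2\operatorname{diam}M\}$, form
$$\min\Big\{0,\ \inf_{\mathfrak a}\ \varepsilon\,\frac{r_{\mathfrak a}^2}{\varrho^2}\,\beta_{\mathfrak a}(\gamma,\lambda)\Big\},$$
where $\mathfrak a$ runs over anchors of type $(k,\varrho)$. Let $\Xi(\gamma,\lambda)$ be the sum of these functions and their reversed versions.

Only anchors with $|\lambda-\log\rho_0|\le2$ matter. Locally in $\lambda$ they lie in a compact set. So $\Xi$ is continuous, each negative infimum is attained, and $-C\varepsilon\le\Xi\le0$.

We minimize
$$\mathcal F=\lambda+\frac N{\rho^2}\,|\mathcal E_{a,b}\gamma-\gamma^*|^2+\Xi(\gamma,\lambda)-KE(\gamma)$$
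over $\gamma\in\Lambda$, $\gamma^*\in\mathcal C$, and $(a,b)$ in the cone with $\rho\le\rho_*$. Let $\delta=\operatorname{dist}(\Lambda,\mathcal C)>0$. A minimum exists, because $\mathcal F\to+\infty$ as $\rho\to0$ or $|\gamma^*|\to\infty$. Write $\Delta=\mathcal E_{a,b}\gamma-\gamma^*$ and $Z=N|\Delta|^2/\rho^2$.

We may assume $\delta\le\rho_*$. Compare with a pair realizing $\delta$, taking $a=b$ and $\rho=\delta$. At the minimum this gives $\lambda+Z\le\log\delta_1$, where $\delta_1=\delta e^{CK}$. Hence $\rho\le\delta_1$ and $|\Delta|\le\delta_1$.

It therefore suffices to show that $\rho\ge\kappa'/K$ whenever $\delta_1$ is below a threshold depending only on $M$. In particular we may assume $\rho<\rho_*$.

### Step 2: first-order conditions

Replace each negative summand of $\Xi$ by the smooth upper support that Lemma 6(b) gives for a minimizing anchor. Replace each remaining summand by $0$. The result $\tilde\Xi$ is a function of $\gamma$ plus a function of $\lambda$, and
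$$|\tilde\Xi_\lambda|+|\tilde\Xi_{\lambda\lambda}|\le C\varepsilon\le\tfrac12.$$
The modified $\mathcal F$ still has a local minimum. Put
$$V=1+\tilde\Xi_\lambda-2Z,\qquad\alpha_a=-\frac{2N}{\rho^2}\langle\Delta,\partial_a\mathcal E_{a,b}\gamma\rangle,\qquad\alpha_b=-\frac{2N}{\rho^2}\langle\Delta,\partial_b\mathcal E_{a,b}\gamma\rangle.$$
Dilating $(a,b)$ gives $V=a\alpha_a+b\alpha_b$. This rules out $\Delta=0$.

Since $\Delta$ is a short chord of $TM$, its tangential part at $\gamma^*$ has length at least $|\Delta|/2$. Minimality in $\gamma^*$ therefore forces $\gamma^*\in\partial\mathcal I$. Let $\nu,r,k^*$ be given by Lemma 3 at $\gamma^*=(x^*,p^*)$.

By Lemma 3(a), the covector $-\langle\Delta,\cdot\rangle$ is nonnegative wherever $\nu>0$. It is thus a multiple of $\nu$, with factor comparable to $|\Delta|$. For small $\delta_1$ this yields
$$\alpha_a\sim\alpha_b\sim N|\Delta|/\rho^2,$$
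with constants independent of $L_0$. Choose $L_0$ larger than the resulting bounds for $\alpha_a/\alpha_b$ and $\alpha_b/\alpha_a$.

Suppose $a=-L_0b$. Then $\lambda_b>L_0\lambda_a>0$, so the direction $(\lambda_b,-\lambda_a)$ points into the cone. Along it, $\mathcal F$ has derivative $-\alpha_a\lambda_b+\alpha_b\lambda_a<0$, a contradiction. The other edge is symmetric, so $(a,b)$ is interior.

If $a=b$, then $V>0$, so we may replace $\lambda$ by one of its smooth branches and keep the local minimum. In every case $\alpha_b=V\lambda_b\le C/\rho$. Consequently
$$N|\Delta|\le C\rho,\qquad Z\le C/N,\qquad|\gamma-\gamma^*|\le C\rho,\tag{6.2}$$
where $C$ depends only on $M$ and $L_0$.

Let $k\in T_xM$ be a unit vector within $C\rho$ of $k^*$. Lemma 3(b) and smoothness of $\Psi$ give $\frac12(p+rk)\in I(x)$ and
$$\Psi(\gamma,r,k)\le C_1\rho,\qquad U[k]\le C(\rho+r^2).\tag{6.3}$$
This fixes $C_1$. We then fix $S$ by Lemma 6.

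### Step 3: the gain from the barrier

Let $\varrho=r_0$ if $r\le r_0$, and let $\varrho=2\operatorname{diam}M$ otherwise. We claim that there is a unit vector $\hat w$ with $|\hat w-k|\le\frac12$ such that, with
$$P=U[\hat w]/\rho^2,$$
the unreversed summands contribute to $\mathcal L\tilde\Xi$ at most
$$C'(\mathcal T+1/\rho)-\kappa\varepsilon\varrho^{-2}P.\tag{6.4}$$

By Lemma 6(b), every summand contributes at most $C'(\mathcal T+1/\rho)$. If $r^2\ge\rho$, then (6.3) and Lemma 6(a) show that the summand for this $\varrho$ and a net point near $k$ is negative. Its minimizing anchor supplies the last term of (6.4).

If $r^2<\rho$, take $\hat w=k$. Then $P\le C/\rho$ by (6.3), and (6.4) holds after increasing $C'$.

Since $U[\hat w]\ge1/\operatorname{tr}R$, in both cases we have
$$P\ge\frac\kappa{\rho^2\mathcal T}.\tag{6.5}$$

### Step 4: an adapted frame

Choose the $0$-frame so that $\xi_1$ is parallel to $k$ and, for $i\ge2$, the vectors $\zeta_i=R\xi_i$ are eigenvectors of the form $U$ restricted to $k^\perp$. This is possible because $Rk$ is $U$-orthogonal to $k^\perp$.

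For $i\ge2$, the component of $\xi_i$ orthogonal to $k$ has length $1/|\zeta_i|$. Hence
$$|\xi_1|\le2|\langle\xi_1,\hat w\rangle|,\qquad|\xi_i|\le C/|e_i|+C|\langle\xi_i,\hat w\rangle|.$$
Since $\sum\langle\xi_i,\hat w\rangle^2=\rho^2P$, it follows that
$$\frac{|\xi_1|^2}{\rho^2}\le4P,\qquad\frac1\rho\sum_i|\xi_i||e_i|\le\frac C\rho+C\sqrt{P\mathcal T}.\tag{6.6}$$

For each frame vector $e$ we now construct a curve $\gamma^*_\tau$ in $\mathcal C$. Its velocity will be $e^*=e^\circ+\dot bX_0$, where $e^\circ\in T_{\gamma^*}TM$ approximates $e$ and $\dot b$ is determined by $\nu(e^*)=0$. Thus $|\dot b|\le C|e|$.

*Ordinary case: $i\ge2$ or $r>r_0$.* Take $|e^\circ-e|\le C\rho|e|$. For $i\ge2$, the relations $\zeta_i\perp k$ and $\langle p^*,k^*\rangle=-r/2$ give
$$|\langle\eta^*,k^*\rangle|\le C\big(|\xi|+\rho|e|+r|e|\big).$$
So Lemma 3(d) applies to $e^*/(C|e|)$, with $\mu=\rho+|\xi|/|e|$. If $r>r_0$, it also applies for $i=1$, with $L=C/r_0$.

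*Exceptional case: $i=1$ and $r\le r_0$.* Take $e^\circ$ with $\xi^\circ=0$ and $|e^\circ-e|\le C(\rho|e|+|\xi|)$, and use Lemma 3(c).

### Step 5: second-order conditions

Vary $(\gamma,a,b,\gamma^*)$ along $(\gamma_\tau,a,b+\tau\dot b,\gamma^*_\tau)$, where $\gamma_\tau$ is the $0$-line with velocity $e$. Dots now denote derivatives in $\tau$.

The curve $\mathcal E_{0,\tau\dot b}\gamma_\tau$ differs from a $0$-line by the vertical acceleration $2\dot b\eta$. Using (6.2), we therefore get
$$|\ddot\Delta|\le C|\dot b||e|+C'\big(\rho|e|+|\xi|\big)|e|.$$
Also $|\dot\Delta|\le C\rho|e|$ in the ordinary case, and $|\dot\Delta|\le C(\rho|e|+|\xi|)$ in the exceptional case.

Apart from the terms $D_0^2\tilde\Xi[e]-KD_0^2E[e]$, the second derivative of $\mathcal F$ is
$$V\lambda_{bb}\dot b^2+(\tilde\Xi_{\lambda\lambda}+4Z)\dot\lambda^2+\frac{2N}{\rho^2}\Big(-4\dot\lambda\langle\Delta,\dot\Delta\rangle+|\dot\Delta|^2+\langle\Delta,\ddot\Delta\rangle\Big).$$
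Choose $N$ large and $\varepsilon$ small. By (6.1) and (6.2), this expression is at most
$$-\kappa\frac{\dot b^2}{\rho^2}+C\frac{|\dot b||\dot\Delta|}{\rho^2}+2N\frac{|\dot\Delta|^2}{\rho^2}+C\frac{|\ddot\Delta|}\rho.$$
The first term absorbs the terms containing $\dot b$. What remains is at most $C'(|e|^2+|\xi||e|/\rho)$, plus $CN|\xi_1|^2/\rho^2$ in the exceptional case.

Sum over the frame using (6.6), and add (6.4). The total is at most
$$C'\big(\mathcal T+1/\rho+\sqrt{P\mathcal T}\big)+CNP\,\mathbf 1_{\{r\le r_0\}}-\kappa\varepsilon\varrho^{-2}P.$$
Choose $r_0$ so small that $\kappa\varepsilon r_0^{-2}\ge2CN$. By Young's inequality and (6.5), the total is then at most
$$C'\Big(\mathcal T+\frac1\rho\Big)-\frac{\kappa'}{\rho^2\mathcal T}.\tag{6.7}$$
The same bound holds for a $1$-frame together with the reversed summands, varying $a$ instead of $b$.

### Step 6: conclusion

If each line $\gamma_\tau$ is replaced by a curve in $\Lambda$ with the same velocity, the second derivative of $\mathcal F$ becomes nonnegative. The change caused by this replacement depends only on $d_\gamma\mathcal F$ and the difference of the two accelerations.

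Lemma 4 therefore bounds the sum of these changes by
$$C(1+B)|d_\gamma\mathcal F|\le C'(1+B)(1/\rho+K),$$
where we used (6.2) and Lemma 6(b). Combining this with (6.7) and (4.1), for large $K$ we obtain
$$\kappa K\mathcal T+\frac{\kappa'}{\rho^2\mathcal T}\le C'(1+B)\Big(\frac1\rho+K\Big).$$
The left side is at least $\kappa'\sqrt K/\rho$. With $K=K_0(1+B)^2$ and $K_0$ large, it follows that $\rho\ge\kappa'/K$, as required. ∎

## 7. Proof of Theorem 1

### Second derivatives

Let $u$ be a classical solution. With $W=\nabla^2u-A(x,\nabla u)$, it solves
$$\log\det W=b(x,\nabla u),\qquad b(x,p)=\log\frac{f(x)}{g(\exp_xp)\,|\det Y_1|}.$$
By Proposition 7, $\Lambda$ lies in a fixed compact subset of $\mathcal I$, on which $A$ is smooth. Constants may now depend on the $C^2$ norms of $\log f$ and $\log g$.

We adapt the computation of [TW], using a subsolution as a barrier as in [JTY]. Put
$$\mathcal P\varphi=W^{ij}(\varphi_{ij}-A_{ij,p_l}\varphi_l)-b_{p_l}\varphi_l,\qquad\Theta=\operatorname{tr}W+\operatorname{tr}W^{-1}.$$
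By (2.2), $p_lA_{p_l}-A=\partial_tA_t|_{t=1}\ge\kappa$. Hence $\mathcal P(-u)\ge\kappa\operatorname{tr}W^{-1}-C$.

Differentiating the equation once gives $|\mathcal P\nabla u|\le C(1+\operatorname{tr}W^{-1})$. Therefore
$$\mathcal P\big(\tfrac12|\nabla u|^2\big)\ge\operatorname{tr}W-C\operatorname{tr}W^{-1}-C.$$
For a suitable $C_2$, the function $\varphi=\frac12|\nabla u|^2-C_2u$ thus satisfies $\mathcal P\varphi\ge\Theta-C$. Its oscillation is bounded.

Maximize $\log W[\xi]+K_1\varphi$ over unit tangent vectors $\xi$. At the maximum, choose an orthonormal frame diagonalizing $W$, with largest eigenvalue $W_{11}$, and extend it by radial parallel transport. We may assume $W_{11}\ge1$.

Differentiate the equation twice and commute derivatives. Since $|\mathcal P(A_{11}(x,\nabla u))|\le C\Theta$, we get
$$\mathcal PW_{11}\ge\sum_{i,j}W^{ii}W^{jj}W_{ij,1}^2+W_{11}^2\sum_iW^{ii}A_{ii,p_1p_1}-CW_{11}\Theta.$$
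In the second sum, the terms with $i\ge2$ are nonnegative by (MTW), and the term with $i=1$ contributes $O(W_{11})$. Moreover $W_{11,i}=W_{1i,1}+O(W_{11})$, so
$$\sum_iW^{ii}\frac{W_{11,i}^2}{W_{11}^2}\le\frac1{W_{11}}\sum_{i,j}W^{ii}W^{jj}W_{ij,1}^2+C\Theta.$$
Hence $\mathcal P\log W_{11}\ge-C\Theta$. For large $K_1$, the maximum principle gives $\Theta\le C$ at the maximum point. So $W\le C$ everywhere, and the equation gives $W\ge\kappa$.

The equation is now uniformly elliptic, and it is concave in $\nabla^2u$. The Evans–Krylov and Schauder estimates [GT, Chapters 6 and 17] bound $u$, normalized to have mean zero, in $C^{k+2,\alpha}$ in terms of the data in part 2. The same holds for $v$.

### Existence

For smooth $f,g$, transport $f_\tau=(1-\tau)g+\tau f$ to $g$. At $\tau=0$, the function $u=0$ is a classical solution.

The linearization of $u\mapsto g(T)\operatorname{Jac}T$ is $\psi\mapsto\operatorname{div}(f_\tau W^{-1}\nabla\psi)$, which is an isomorphism between Hölder spaces of mean-zero functions. So the set of $\tau$ admitting a classical solution is open. It is closed by Proposition 7 and the estimates above for $u$ and $v$. Hence a classical solution exists at $\tau=1$, and by §4 its map is the optimal one.

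### Approximation

For densities of finite regularity, approximate $\log f$ and $\log g$ by smooth functions and normalize the masses. This can be done with gradient bound $B+1$ and, in part 2, with controlled $C^{k,\alpha}$ norms.

The potentials are uniformly Lipschitz and semiconvex. A subsequence therefore converges uniformly to an optimal potential, with gradients converging almost everywhere. Proposition 7 passes to the limit and gives part 1, after enlarging $C$. The estimates for $u$ and $v$ pass to the limit and give part 2. ∎
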